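\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\bb}{{\boldsymbol\beta}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\PP}{\mathbb P}
\newcommand{\sE}{\mathsf E}
\newcommand{\sV}{\mathsf V}
\newcommand{\sH}{\mathsf H}
\newcommand{\sF}{\mathsf F}

\begin{document}

\title[The arctic curve of the Twenty-Vertex model]{A direct proof of the arctic curve formula for the Twenty-Vertex model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the formula of Debin, Di Francesco and Guitter for the arctic curve of the Twenty-Vertex (20V) model with domain wall boundary conditions, for all admissible integrable weights. The formula was found by the tangent method, which displaces one path and assumes that it leaves the curve tangentially. We displace many paths at once, so that errors exponential in the side of the square become negligible. The partition function may then be replaced by a Cauchy determinant, and the tangency assumption by an exchange of paths between two configurations. One argument covers all six portions of the curve. It needs neither a saddle point analysis nor monotonicity of the measure.
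\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The 20V model and its integrable weights}
The \emph{Twenty-Vertex (20V) model} \cite{Kel,Bax} is the ice model on the triangular lattice. We place the nodes at integer points, direct the edges east, southeast and south, and keep the nodes of an $n\times n$ square. Each edge is empty or occupied, and each node has as many occupied incoming edges as outgoing ones. The occupied edges form paths that may touch but do not cross.

The Domain Wall Boundary Conditions of \cite{DFG} fix the edges that leave the square. For DWBC2, those on the left and bottom sides are occupied, except for the diagonal edges at the upper left and lower right corners, and all others are empty. For DWBC1 these two diagonal edges are occupied as well. Everything below applies to both choices.

The weights depend on parameters with $0<\eta<\lambda<\pi-\eta$ and $|\mu|<\lambda-\eta$. We set
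\[
\gamma=2\eta,\quad L=\pi-\gamma,\quad \alpha=\frac\pi L,\quad u=\lambda-\eta,\quad t=\frac{u-\mu}2,\quad \nu=\frac{u+\mu}2 ,
\]
so that $0<t<u<L$ and $t+\nu=u$. For $0<\theta<L$ let
\[
a(\theta)=\sin(\theta+\gamma),\quad b(\theta)=\sin\theta,\quad c=\sin\gamma,\quad \tau=\frac ba,\quad \varphi=\frac c{ab}.
\]
Note that $a(L-\theta)=b(\theta)$ and $(\log\tau)'=\varphi$.

Give the horizontal, diagonal and vertical lines the \emph{angles} $0$, $t$ and $u$. Shift the diagonal lines slightly, so that each node splits into three crossings of a Kagome lattice. A crossing of two lines whose angles differ by $\theta$ carries Six-Vertex (6V) weights: $a(\theta)$ if its edges are all empty or all occupied, $b(\theta)$ if a single path goes straight, and $c$ if a single path turns. The weight of a node is the product of its three crossing weights, summed over the states of the small triangle. By the Yang-Baxter equation it does not depend on the direction of the shift. These are the weights $\omega_0,\dots,\omega_6$ of \cite[Section 2.2]{DDFG}. An empty node and a node crossed by one vertical path have respective weights
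\begin{equation}\label{eq:omega}
\omega_0=a(u)a(t)a(u-t),\qquad \omega_1=b(u)a(t)b(u-t).
\end{equation}
We write $\PP$ for the resulting probability measure.

\subsection{The arctic curve and the tangent method: earlier work}
Six frozen phases occur. We name them after their occupied directions: $\sE$ (none), $\sV$, $\sH$, and their complements $\mathsf{HDV}$, $\mathsf{HD}$, $\mathsf{DV}$. Rescale the domain to the unit square. A relatively open subset is \emph{frozen} in the phase $\sF$ if the number of its nodes that are not of type $\sF$ is $o(n^2)$ in probability. The \emph{arctic curve} is the inner boundary of the frozen area that lines the sides of the square. This is the macroscopic notion used for limit shapes; we do not follow the single outermost path.

Debin, Di Francesco and Guitter \cite[Theorem 5.1]{DDFG} gave parametric equations for this curve. They used the tangent method of Colomo and Sportiello \cite{CS}, taking its tangency assumption for granted. Their computation combines a refined 20V/6V identity, the asymptotics of the 6V one-point function from \cite{CP}, and an extremization over four auxiliary variables for each of two geometries.

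For the 6V model, the tangent method was justified by Aggarwal \cite{Agg} at the ice point. Liao and Zhang \cite{LZ} treated $c\ge\max(a,b)$, obtained the edge fluctuations as well, and listed the 20V model as a possible extension. Both proofs use stochastic monotonicity, which is not available for general weights. Bufetov \cite{Buf} has announced the 6V limit shape in the part $\Delta\le1/2$ of the disordered regime. We know of no earlier proof for the 20V model.

Here we displace $M$ paths, with $n^{2/3}\le M=o(n)$. The effects we measure have size $e^{Mn}$, so any factor $e^{o(Mn)}$ can be ignored. This removes the fine asymptotics of the one-point function, and it makes the interaction between touching paths irrelevant.

Several ingredients are borrowed. The reduction to the 6V model is from \cite{DFG}, and the complementation of vertical edges is from \cite{DDFG}. Several displaced paths appear in the multirefined tangent method \cite{DR}. The Laplace representation of the Izergin determinant is from \cite{ZJ}, and its weight is compared with a solvable one in \cite{BL,LZ}. The exchange of two height functions is a deterministic form of Sheffield's cluster swapping \cite{She}. The only results on the model that we quote without proof are the Yang-Baxter equation and Izergin's formula.

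\subsection{Plan of the paper}
Section~\ref{sec:pf} estimates the partition function with $M$ modified columns. Section~\ref{sec:paths} turns this into a generating function for the positions of $M$ paths, and states two bounds for free paths. Section~\ref{sec:exchange} contains the exchange argument. The main result, Theorem~\ref{thm:main}, is stated and proved in Section~\ref{sec:curve}. Section~\ref{sec:conclusion} contains closing remarks, and two elementary counts are carried out in Appendices~\ref{app:strip} and~\ref{app:free}.

Throughout, $M=M(n)$ is any sequence of multiples of $4$ with $n^{2/3}\le M=o(n)$. For $z=(x,y)\in[0,1]^2$ we write $nz$ for the corresponding point of $[1,n]^2$.

\section{The 20V/6V correspondence: modified columns}\label{sec:pf}

Give the last $M$ columns angles $p_1,\dots,p_M$ in a fixed compact subset of $(t,L)$, numbering them from the right. Divide the weights in each column by its own $\omega_0$, and call the partition function $Z(p_1,\dots,p_M)$. The function $s(\theta)=\sin(\alpha\theta)/\sin\theta$ is even, analytic and positive on $(-L,L)$.

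\begin{thm}\label{thm:pf}
We have
\[
\log\frac{Z(p_1,\dots,p_M)}{Z(u,\dots,u)}=n\sum_{k=1}^M f(p_k)+O(M^2+n),\qquad
f(p)=\log\frac{s(p-u)\,s(u)}{s(0)\,s(p)} .
\]
\end{thm}

\begin{proof}
Use the Yang-Baxter equation to slide the diagonal lines out of the square: those with empty ends to the northeast, the others to the southwest. The ice rule then forces all their crossings to be empty or full. These crossings have weights $a$, which cancel in our normalization. What remains is the 6V model with domain wall boundaries and weights $(1,b/a,c/a)$.

For distinct row angles $\theta_1,\dots,\theta_n$ and column angles $p_1,\dots,p_n$ with $0<p_i-\theta_j<L$, Izergin's formula \cite{Ize} gives the partition function of this model as
\[
Z=\frac{\prod_{i,j}b(p_i-\theta_j)}{\prod_{i<j}|\sin(p_i-p_j)\sin(\theta_i-\theta_j)|}\;\bigl|\det\varphi(p_i-\theta_j)\bigr| .
\]
For $0<\theta<L$ we have
\[
\varphi(\theta)=\cot\theta-\cot(\theta+\gamma)=\int_{\mathbb R}e^{\theta x}\,\frac{e^{\gamma x}-1}{e^{\pi x}-1}\,dx,
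\qquad
\frac{\alpha}{\sin\alpha\theta}=\int_{\mathbb R}\frac{e^{\theta x}}{1+e^{Lx}}\,dx .
\]
The ratio of the two densities is positive and continuous, and it tends to $1$ at $\pm\infty$. For either density $\rho$, Andr\'eief's identity reads
\[
\det\Bigl(\int e^{(p_i-\theta_j)x}\rho(x)\,dx\Bigr)=\int_{x_1<\dots<x_n}\det(e^{p_ix_k})\det(e^{-\theta_jx_k})\prod_k\rho(x_k)\,dx_k .
\]
The integrand has constant sign, because a nonzero combination of $n$ real exponentials has fewer than $n$ zeros. Replacing $\varphi(\theta)$ by $\alpha/\sin\alpha\theta$ therefore changes the determinant by a factor $e^{O(n)}$, uniformly in the angles. The new determinant is a Cauchy determinant, so
\[
Z=e^{O(n)}\,\frac{\prod_{i<j}s(p_i-p_j)\,s(\theta_i-\theta_j)}{\prod_{i,j}s(p_i-\theta_j)} .
\]
By continuity this also holds for coinciding angles. Set all $\theta_j=0$ and $p_i=u$ for $i>M$.
\end{proof}

The function $f$ is the one found for a single modified column in \cite{CP}.

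\section{Defect paths: generating functions}\label{sec:paths}

\subsection{One path model for two frozen phases}
Fix $\sF=\sE$ or $\sF=\sV$. An edge is a \emph{defect} if its state differs from its state in $\sF$. For $\sF=\sV$ we also turn the picture upside down. In both cases the defects form paths. Their steps go south, east, and either southeast (for $\sE$) or northeast (for $\sV$).

We divide all node weights by that of the frozen node, and write $w$ for the product of the resulting weights. Since $a(L-\theta)=b(\theta)$, the defect paths have crossing weights $(1,b/a,c/a)$ in both cases, provided the horizontal, diagonal and vertical lines are given the angles
\begin{equation}\label{eq:angles}
(0,t,u)\quad\text{for }\sE,\qquad\qquad (0,-t,L-u)\quad\text{for }\sV .
\end{equation}

Let $p$ range over $(u,L)$ for $\sE$ and over $(t,u)$ for $\sV$. With the upper sign for $\sE$, put
\begin{equation}\label{eq:beta}
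\beta=\pm\log\bigl(\tau(p)\tau(p-t)\bigr),\quad
\Lambda=-\log\bigl(\tau(|p-u|)\tau(p-t)\bigr),\quad
g=\begin{cases}f(p)&\text{for }\sE,\\ f(p)+\beta&\text{for }\sV.\end{cases}
\end{equation}
By \eqref{eq:omega}, $e^\beta$ is the weight of a node crossed by one vertical defect path in a column of angle $p$. As $p$ moves away from $u$, $\beta$ increases from a finite value $\beta_0$ to $\infty$. We regard $\Lambda$ and $g$ as analytic functions of $\beta>\beta_0$.

The \emph{height} $h$ is the function on triangular faces that vanishes along the right side and increases by one when we cross a defect from its left to its right. It does not decrease downwards, and path number $k$ separates $\{h\ge k\}$ from $\{h<k\}$. More generally, a \emph{height function} is an integer function whose increments across edges, from left to right, are $0$ or $1$. This class is closed under $\max$, $\min$ and the addition of integers.

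Let $d$ be the number of columns to the right of a face. The heights defined for $\sE$ and for $\sV$ add up to $d$. In both cases, $h\le0$ on the top side, $h\ge d$ on the bottom side, and $|h|\le 2d+1$ everywhere.

\subsection{The positions of \texorpdfstring{$M$}{M} paths}
Call the last $M$ columns the \emph{strip}, the other columns the \emph{rectangle}, and the faces between them the \emph{cut}. The \emph{middle rows} are those at distance more than $2M$ from the top and bottom sides. Let $\cC$ be the set of restrictions of configurations to the rectangle, cut included.

\begin{lemma}\label{lem:ext}
\textup{(i)} In the middle rows of the strip and of the cut, $0\le h\le d$. There are configurations $h^-$ and $h^+$ with $h^-=0$ and $h^+=d$ there.

\textup{(ii)} Let $G$ be a height function on the rectangle with the prescribed values on its top, left and bottom sides. If $G^-\le G\le G^+$ on the cut, for two configurations $G^-\le G^+$, then $G\in\cC$.
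\end{lemma}

\begin{proof}
(i) It suffices to treat $\sE$, where $h\ge0$. Walk southeast to the right side between two consecutive diagonal lines. The height can drop only at the $d$ vertical edges, so $h\le d$. For $h^-$, occupy exactly the edges below the diagonal $x+y=1$, and those on it for DWBC1. For $h^+$, let the diagonal paths go straight, and let the path in row $j$ go east to column $j$ and then south.

(ii) Prolong each defect that crosses the cut along its own line. This extends $G$ to a height function $\hat G$ on the strip. Then $\max(G^-,\min(\hat G,G^+))$ equals $G$ on the cut and has the prescribed values on the other three sides of the strip.
\end{proof}

Let $y_k$ be the height at which path $k$ crosses the cut, that is, half the number of faces of the cut with $h\ge k$. For \emph{tilts} $\bb=(\beta_1\ge\dots\ge\beta_M)$ in a bounded subset of $[\beta_0,\infty)$, define
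\[
W(\bb)=\sum_{h\in\cC}w(h)\,e^{\sum_{k=1}^M\beta_ky_k},\qquad
Q_\bb(h)=\frac{w(h)\,e^{\sum_{k=1}^M\beta_ky_k}}{W(\bb)} .
\]
We write $W_0$ and $Q_0$ when all the tilts equal $\beta_0$.

\begin{thm}\label{thm:tilt}
We have $W(\bb)=W_0\exp\bigl(n\sum_k(g(\beta_k)-g(\beta_0))+o(Mn)\bigr)$. Moreover $\PP(\cE)\le e^{o(Mn)}Q_0(\cE)$ for every $\cE\subset\cC$.
\end{thm}

\begin{proof}
Give the $k$-th column from the right the angle that corresponds to $\beta_k$. Appendix~\ref{app:strip} shows that, for each $h\in\cC$, the ways of filling the strip have total weight $\exp(\sum_k\beta_ky_k+o(Mn))$. This gives the second claim, and the first follows from Theorem~\ref{thm:pf}. For $\sV$, normalizing by $\omega_1$ instead of $\omega_0$ adds the factor $e^{n\beta_k}$ for column $k$, which accounts for the term $\beta$ in $g$.
\end{proof}

\subsection{Free paths}
Let $nz$ be a point of the rectangle, $z=(x,y)$. A system of \emph{free paths} is a configuration of finitely many defect paths in the vertically infinite band between the vertical line through $nz$ and the cut. The paths start on the first line and end on the cut. Put
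\[
\Phi_z(\beta)=\beta y+(1-x)\Lambda(\beta).
\]

\begin{lemma}\label{lem:free}
The following hold uniformly in $z$, for systems of $r=O(M)$ free paths.

\textup{(i)} Fix the starting edges within distance $o(n)$ of $nz$, and attach to each path a tilt $\beta_k$ from a fixed finite subset of $(\beta_0,\infty)$. Then
\[
\sum w\,e^{\sum_k\beta_ky_k}\le\exp\Bigl(n\sum_k\Phi_z(\beta_k)+o(Mn)\Bigr).
\]

\textup{(ii)} Fix $\beta>\beta_0$ and one side of the line through $nz$ with slope $\Lambda'(\beta)$. There is a family of systems with common starting edges, all running on that side at distance between $3$ and $o(n)$ from the line, such that
\[
\sum w\,e^{\beta\sum_ky_k}\ge\exp\bigl(nr\,\Phi_z(\beta)-o(Mn)\bigr).
\]
\end{lemma}

The proof is in Appendix~\ref{app:free}.

\section{Exchanging paths between two configurations}\label{sec:exchange}

\subsection{The exchange}
Let $h_1,h_2$ be height functions, $j$ an integer and $U$ a set of faces of the rectangle. Suppose that $h_2-h_1=j$ on every face outside $U$ that is adjacent to $U$. The \emph{exchange along $U$} replaces $(h_1,h_2)$ by $(h_2-j,h_1+j)$ on $U$. Let $\partial U$ be the set of edges between $U$ and its complement. We call $U$ \emph{short} if $|\partial U|=O(n^2/M)$.

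The difference $h_2-h_1$ changes by at most one across an edge. So we may take for $U$ any union of components of $\{h_2-h_1>j\}$, or of $\{h_2-h_1<j\}$. For either type of set, different values of $j$ give disjoint boundaries. Among any $M/16$ values of $j$, one therefore gives a short set.

\begin{lemma}\label{lem:swap}
An exchange produces two height functions. An exchange along a short set changes $w(h_1)w(h_2)$ by a factor $e^{o(Mn)}$. A given pair arises from at most $e^{o(Mn)}$ pairs by such exchanges with $j=O(n)$.
\end{lemma}

\begin{proof}
Exchanging has no effect on a face where $h_2-h_1=j$. So the two configurations simply trade the states of the edges that have a side in $U$. A node not incident to $\partial U$ either keeps both of its environments or trades them, so the weight changes by $e^{O(|\partial U|)}$. Given $U$ and $j$, the exchange is an involution. Finally $U$ is determined by $\partial U$ up to complementation, which leaves $e^{O(n^2M^{-1}\log n)}=e^{o(Mn)}$ choices.
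\end{proof}

\subsection{Removing the tilt}
From now on we fix $\beta^+>\beta^->\beta_0$ and write $Q=Q_\bb$, where
\[
\beta_k=\beta^+\ \text{ for }k\le M/2,\qquad \beta_k=\beta^-\ \text{ for }k>M/2 .
\]

\begin{lemma}\label{lem:compare}
Let $\cE\subset\cC$, and let $\cE'$ be the set of elements of $\cC$ within uniform distance $4M$ of an element of $\cE$. Then $\PP(\cE)\le e^{o(Mn)}Q(\cE')$.
\end{lemma}

\begin{proof}
Take $(h_1,h_2)\in\cE\times\cC$. The two functions agree on three sides of the rectangle and differ by at most $2M+1$ on the cut. Choose $j\in[3M,4M]$ such that $\{h_2-h_1>j\}$ and $\{h_2-h_1<-j\}$ are both short. Exchange along these two sets, with shifts $j$ and $-j$. Nothing changes on the sides or on the cut, so both functions stay in $\cC$ and keep their $y_k$. The new $h_2$ is within $j$ of the old $h_1$, hence lies in $\cE'$. Lemma~\ref{lem:swap} gives $Q_0(\cE)\le e^{o(Mn)}Q(\cE')$, and Theorem~\ref{thm:tilt} concludes.
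\end{proof}

\subsection{Rerouting paths along a line}
The next lemma replaces the tangency assumption. It involves the usual action of the tangent method,
\[
A_z(\beta)=g(\beta)-\Phi_z(\beta)=g(\beta)-\beta y-(1-x)\Lambda(\beta).
\]
Informally, paths that pass beyond $z$ could follow a straight line of slope $\Lambda'(\beta)$ from there. If this gains more weight than Theorem~\ref{thm:tilt} allows, they are unlikely to be there.

\begin{lemma}\label{lem:reroute}
Fix $\beta>\beta_0$ and $C,\delta>0$. Let $nz$ be a point of the rectangle with
\begin{equation}\label{eq:gain}
A_z(\beta)\le\min\bigl(A_z(\beta^-),A_z(\beta^+)\bigr)-\delta .
\end{equation}
Suppose that the line through $z$ with slope $\Lambda'(\beta)$ meets the right side at distance at least $\delta$ from the corners. Let $\ell$ be its part between $nz$ and the cut, and let $m\in\{M/4,3M/4\}$. Uniformly in $z$, the following events have $Q$-probability at most $e^{-\delta Mn/8+o(Mn)}$:
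\begin{itemize}
\item[(a)] when $\beta>\beta_m$, the event that $h(nz)\ge m$ and $|h|\le CM$ along $\ell$;
\item[(b)] when $\beta<\beta_m$, the event that $h(nz)\le m$ and $|h|\le CM$ along $\ell$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Call the event $\cE$ and take $h\in\cE$. Let $h'$ be one of the systems of $r=\lceil(C+1)M\rceil$ free paths below $\ell$ given by Lemma~\ref{lem:free}(ii). Normalize $h'$ to vanish below its paths, so that $h'=-r$ along $\ell$.

For an integer $j\in[m-M/8,\,m-M/16]$, let $U$ be the set of faces of the rectangle below $\ell$ on which $h<h'+j$. This inequality fails on three sides of that region:
\begin{itemize}
\item along $\ell$, where $h\ge-CM\ge j-r$;
\item on the vertical line below $nz$, where $h\ge m-O(1)$;
\item on the bottom side, where $h\ge M$.
\end{itemize}
So we may exchange along $U$, and we choose $j$ such that $U$ is short. Below $\ell$, this replaces $h$ by $\tilde h=\max(h,h'+j)$, and $h'+j$ by $h''=\min(h,h'+j)$.

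Extend $h$ to a configuration. On the cut we have $h\le\tilde h\le\max(h,h^+)$, since $j\le M\le h^+$ there below $\ell$. Hence $\tilde h\in\cC$ by Lemma~\ref{lem:ext}. The function $h''$ is a system of $r$ free paths with the same starting edges as $h'$. We number the paths of both $h'+j$ and $h''$ by $j-r<k\le j$. Then
\[
\tilde y_k=\max(y_k,y_k'),\qquad y_k''=\min(y_k,y_k')\qquad(1\le k\le j).
\]
All other exit heights are unchanged. For $k\le0$ this is because $h\ge0$ on the cut below $\ell$.

Before the exchange, the paths of $h$ have tilts $\beta_k$ and the free paths have tilt $\beta$. After it, for $1\le k\le j$, give path $k$ of $\tilde h$ the tilt $\tilde\beta_k=\max(\beta_k,\beta)$ and path $k$ of $h''$ the tilt $\beta_k''=\min(\beta_k,\beta)$. Keep all other tilts. The sequence $\tilde\bb$ is nonincreasing, and by the rearrangement inequality
\[
\beta_ky_k+\beta y_k'\le\tilde\beta_k\tilde y_k+\beta_k''y_k''\qquad(1\le k\le j).
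\]
Summing over $h$ and $h'$, and using Lemmas~\ref{lem:swap} and~\ref{lem:free}, we get
\[
Q(\cE)\,W(\bb)\,e^{nr\Phi_z(\beta)}\le e^{o(Mn)}\max_j\Bigl[W(\tilde\bb)\,e^{n\sum_k\Phi_z(\beta_k'')}\Bigr].
\]
By Theorem~\ref{thm:tilt} this becomes
\[
\log Q(\cE)\le n\max_j\sum_{1\le k\le j,\ \beta_k<\beta}\bigl(A_z(\beta)-A_z(\beta_k)\bigr)+o(Mn).
\]
The sum has at least $M/8$ terms, and each is at most $-\delta$.

(b) This is the mirror image of (a). Put the free paths above $\ell$, with $h'=0$ above them. Take $j\in[m+M/16,\,m+M/8]$ and exchange on the faces above $\ell$ where $h>h'+j$. This set avoids $\ell$, the vertical line above $nz$, and the top side, where $h\le0$. On the cut above $\ell$ we have $h\le M$ and $h^-\le0$. So $\tilde h=\min(h,h'+j)$ lies in $\cC$, and only the exit heights with $j<k\le M$ change. For these $k$, give $\tilde h$ the smaller tilt and $h''$ the larger one. The final sum runs over $j<k\le M$ with $\beta_k>\beta$, and again has at least $M/8$ terms.
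\end{proof}

\section{The arctic curve}\label{sec:curve}

We can now state the main result. The coordinates in the statement are the original ones.

\begin{thm}\label{thm:main}
Let $\eta,\lambda,\mu$ be admissible, and put
\begin{gather*}
R(\xi)=\frac{\cot(\xi+u)-\cot\xi+\alpha\cot(\alpha\xi)-\alpha\cot(\alpha(\xi+u))}{\varphi(\xi+\nu)+\varphi(\xi+u)},\\[4pt]
S_n(\xi)=\frac{\varphi(\xi+\nu)+\varphi(\xi)}{\varphi(\xi+\nu)+\varphi(\xi+u)},\qquad
S_s(\xi)=\frac{\varphi(\xi+\nu)-\varphi(-\xi)}{\varphi(\xi+\nu)+\varphi(\xi+u)} .
\end{gather*}
The arctic curve $\cA$ of the 20V model with DWBC1 or DWBC2 consists of three portions and their images under the half-turn $(x,y)\mapsto(1-x,1-y)$. The ``normal'' and ``shear'' portions are
\begin{equation}\label{eq:envelope}
x=1+\frac{\partial_\xi R}{\partial_\xi S},\qquad y=R-S\,\frac{\partial_\xi R}{\partial_\xi S},
\end{equation}
with $S=S_n$ and $\xi\in[0,\pi-\lambda-\eta]$ for the first, and $S=S_s$ and $\xi\in[-\frac{\lambda-\eta+\mu}2,0]$ for the second. The ``final'' portion is obtained from the ``shear'' one by $\mu\to-\mu$ and $x\leftrightarrow y$.

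More precisely, there are six open sets, frozen in the six phases, whose closures cover the sides of the square. Inside the open square, the boundary of the union of these closures coincides with $\cA$. No point of $\cA$ has a frozen neighborhood.
\end{thm}

Values at the ends of the intervals are limits. Clearing denominators gives the expressions printed in \cite[Theorem 5.1]{DDFG}. For $S_s$ one uses
\[
\sin(\xi+\nu)\sin(\xi+\nu+\gamma)+\sin\xi\sin(\gamma-\xi)=\sin(2\xi+\nu)\sin(\nu+\gamma).
\]
The first three subsections treat $\sF=\sE$ and $\sF=\sV$ together, in the coordinates of Section~\ref{sec:paths}.

\subsection{The tangent lines}\label{sec:lines}
Put $p=u+\xi$. The numerator of $R$ is $f'(p)$, and $(\log\tau)'=\varphi$. Differentiating \eqref{eq:beta} with respect to $\beta$ therefore gives
\[
(g',\Lambda')=(R,-S_n)\quad\text{for }\sE,\qquad (g',\Lambda')=(1-R,S_s)\quad\text{for }\sV .
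\]
The equation $A_z'(\beta)=0$ defines the line
\[
\ell_\beta:\quad y=g'(\beta)-(1-x)\Lambda'(\beta).
\]
In the original coordinates this is $y+S\,(x-1)=R$, the line produced by the tangent method.

We claim that
\begin{equation}\label{eq:convex}
\Lambda''>0,\qquad g''\ge0,\qquad 0<g'<1 .
\end{equation}
Since $(\log\varphi)''>0$, the ratio $\varphi(\theta+\epsilon)/\varphi(\theta)$ has positive derivative for $\epsilon>0$. Dividing the numerator and denominator of $S_n$ by $\varphi(\xi+\nu)$ shows that $\partial_\xi S_n<0$. Likewise, dividing both parts of
\[
1-S_s=\frac{\varphi(\xi+u)+\varphi(\xi+L)}{\varphi(\xi+u)+\varphi(\xi+\nu)}
\]
by $\varphi(\xi+u)$ shows that $\partial_\xi S_s<0$. This proves $\Lambda''>0$. Next, by Theorem~\ref{thm:tilt}, $g(\beta)-g(\beta_0)$ is the limit of $(Mn)^{-1}\log\mathbb E_{Q_0}\,e^{(\beta-\beta_0)\sum y_k}$. So $g$ is convex and $0\le g'\le1$. The function $R$ is analytic on $(-\nu,L-u)$, with limits $0$ and $1$ at the ends, so $g'$ is not constant. Hence $g'$ is strictly increasing, and \eqref{eq:convex} follows.

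Let $z(\beta)$ be the point of $\ell_\beta$ with abscissa $x(\beta)=1-g''(\beta)/\Lambda''(\beta)$. This is the point \eqref{eq:envelope}, and
\begin{equation}\label{eq:second}
A_z''(\beta)=\bigl(x-x(\beta)\bigr)\Lambda''(\beta),\qquad A_{z(\beta)}'''(\beta)=-x'(\beta)\Lambda''(\beta).
\end{equation}
As $\xi\to0$ we have $|\partial_\xi S|\to\infty$, so $x(\beta)\to1$. Since $g''\not\equiv0$, the function $x(\beta)$ is not constant. Thus $g''(\beta)>0$ and $x'(\beta)\ne0$ outside a discrete set of $\beta$.

Finally, define
\[
\Omega=\bigcup_{\beta>\beta_0}\{z\in\ell_\beta:\ x(\beta)<x<1\}.
\]
This set is open, because the map sending $(\beta,x)$ to the point of $\ell_\beta$ with abscissa $x$ has nonzero Jacobian for $x>x(\beta)$.

\subsection{The ``normal'' and ``shear'' portions: the region \texorpdfstring{$\Omega$}{Omega} is frozen}
Under $Q$, the two groups of $M/2$ paths stay on either side of $\ell_\beta$ and keep all other paths away from it.

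\begin{lemma}\label{lem:guard}
Let $z\in\ell_\beta$ be a point of the closed square with $x(\beta)<x<1$. If $\beta^-<\beta<\beta^+$ are close enough to $\beta$, there is $\delta'>0$ such that, for large $n$,
\[
Q\bigl(|h(nz)-M/2|\ge M/4\bigr)\le e^{-\delta'Mn}.
\]
\end{lemma}

\begin{proof}
At every point $z'$ of the segment of $\ell_\beta$ from $z$ to the right side, $A_{z'}'(\beta)=0$ and $A_{z'}''(\beta)>0$. By compactness, \eqref{eq:gain} holds along the whole segment with a single $\delta>0$.

On the event in question, take the rightmost point of the segment, within the rectangle, at which $|h-M/2|\ge M/4$. From that point to the cut we have $|h|\le M$. Apply Lemma~\ref{lem:reroute}(a) with $m=3M/4$, or (b) with $m=M/4$, and sum over the $O(n)$ possible points.
\end{proof}

If such a point $z$ were on a side of the square, $h(nz)$ would be deterministic and equal to $\kappa n+O(1)$ for a constant $\kappa$. For large $n$ this is not within $M/4$ of $M/2$, contrary to the lemma. So $\Omega$ lies in the open square, and each $z(\beta)$ lies in the closed square.

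Lemmas~\ref{lem:guard} and~\ref{lem:compare} give $\PP(|h(nz)|>5M)\to0$ for each $z\in\Omega$. As $h$ is Lipschitz, it follows that
\begin{equation}\label{eq:flat}
\max_{z\in\overline\Omega}|h(nz)|=o(n)\quad\text{in probability.}
\end{equation}
Consider a box contained in $\Omega$. The number of defects crossing a vertical segment of the box is the difference of the heights at its ends. So the box has $o(n^2)$ horizontal and diagonal defects. Horizontal segments then give the same bound for vertical defects. Hence $\Omega$ is frozen in the phase $\sF$.

\subsection{The ``normal'' and ``shear'' portions: the frozen region stops there}\label{sec:inner}
We show that no point $z(\beta)$ has a frozen neighborhood. This is a closed condition, so we may assume $g''(\beta)>0$ and $x'(\beta)\neq0$.

Suppose that a disc $D$ centered at $z(\beta)$, intersected with the square, is frozen. Since $D$ meets $\Omega$, its phase is $\sF$. Then $\max_D|h|=o(n)$ in probability. Indeed, suppose $|h|\ge\epsilon n$ somewhere in $D$. Then $|h|\ge\epsilon n/2$ on a ball of radius of order $n$. We can join this ball to $D\cap\Omega$ by order $n$ disjoint chains of faces in $D$, and by \eqref{eq:flat} each chain crosses order $n$ defects.

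We may therefore choose the sequence $M$ so that $|h|\le M$ on $D\cup\overline\Omega$ with probability tending to one. By Lemma~\ref{lem:compare}, for any choice of $\beta^\pm$,
\begin{equation}\label{eq:likely}
Q\bigl(|h|\le5M\text{ on }D\cup\overline\Omega\bigr)\ge e^{-o(Mn)},
\end{equation}
where only faces of the rectangle are considered.

By \eqref{eq:second}, the function $A_{z(\beta)}$ has a cubic inflection at $\beta$. So there are values $\beta^*$ arbitrarily close to $\beta$ with $A_{z(\beta)}(\beta^*)<A_{z(\beta)}(\beta)$. The part of $\ell_\beta$ to the right of $D$ lies in the open set $\Omega$, except for its endpoint. Near that endpoint $\overline\Omega$ fills the square, because $g''(\beta)>0$. We can thus fix $\beta^*$ so that every line of slope $\Lambda'(\beta^*)$ starting close enough to $z(\beta)$ runs within $D\cup\overline\Omega$ to an interior point of the right side.

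Now take $z\in\ell_\beta$ slightly to the right of $z(\beta)$. Then take $\beta^\pm$ as in Lemma~\ref{lem:guard}, so close to $\beta$ that
\[
\beta^*\notin[\beta^-,\beta^+],\qquad A_z(\beta^*)<\min\bigl(A_z(\beta^-),A_z(\beta^+)\bigr).
\]
By Lemma~\ref{lem:guard}, $M/4<h(nz)<3M/4$ outside an event of $Q$-probability $e^{-\delta'Mn}$. Apply Lemma~\ref{lem:reroute} to $\beta^*$ with $C=5$. We use part (a) with $m=M/4$ if $\beta^*>\beta^+$, and part (b) with $m=3M/4$ if $\beta^*<\beta^-$. It follows that the event in \eqref{eq:likely} has $Q$-probability at most $e^{-\delta''Mn}$ for some $\delta''>0$. This is a contradiction.

\subsection{The ``final'' portion and the three symmetric portions}
We return to the original coordinates and write $\Omega_\sE$, $\Omega_\sV$ for the two regions just found. The reflection $x\leftrightarrow y$ exchanges $t$ with $\nu$, hence $\mu$ with $-\mu$, and exchanges $\sV$ with $\sH$. It gives a region $\Omega_\sH$ and the ``final'' portion. A half-turn followed by complementation preserves the weights, exchanges DWBC1 with DWBC2, and sends each phase to its complement. It gives three more regions and portions. By Section~\ref{sec:inner}, no point of $\cA$ has a frozen neighborhood.

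Let $K$ be the union of the closures of the six regions. Since $R$ takes all values in $(0,1)$, $K$ contains the right side, and by symmetry all four sides. It remains to identify $\partial K$ in the open square.

The boundary of $\Omega_\sE$ or $\Omega_\sV$ is contained in the union of its portion, the right side, and the limiting segments at the ends of the range of $\xi$. As $\xi\to0$ and $\xi\to L-u$, the lines tend to the sides $x=1$ and $y=1$. For the remaining end $\xi\to-\nu$, write the ``shear'' lines as
\[
(x+y-1)\,\varphi(\xi+\nu)=f'(\xi+u)-y\,\varphi(\xi+u)-(1-x)\,\varphi(-\xi).
\]
The function $1/\varphi(\xi+\nu)$ has a simple zero at $\xi=-\nu$. So the limiting segment is the part $0\le y\le y_*$ of the diagonal $x+y=1$, where
\[
y_*=\frac{f'(t)}{\varphi(t)+\varphi(\nu)}=-\frac{(\log s)'(t)+(\log s)'(\nu)}{\varphi(t)+\varphi(\nu)} .
\]
Near each interior point of this segment, $\Omega_\sV$ fills the side $x+y>1$. The value $y_*$ is symmetric in $t$ and $\nu$, so $\Omega_{\mathsf{DV}}$ fills the other side of the same segment. The open segment is thus interior to $K$, and so is its image under the half-turn. This proves that $\partial K\subset\cA$ in the open square.

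Conversely, $\cA\subset K$. By \eqref{eq:flat} and symmetry, the rescaled height of the occupied paths converges to an affine function on the closure of each region, and the six functions are different. So two of the closures can meet only along a straight line. Each portion is analytic and not straight, so it meets such a line in a discrete set. Near any other point of the portion, $K$ is the closure of a single region. If this point were interior to $K$, it would have a frozen neighborhood by \eqref{eq:flat}, which is impossible. Hence $\cA\subset\partial K$ in the open square. This completes the proof of Theorem~\ref{thm:main}.\qed

\section{Discussion/Conclusion}\label{sec:conclusion}

Integrability enters the proof only through Theorem~\ref{thm:pf} and the explicit function $\psi$ of Appendix~\ref{app:free}. The exchange argument uses only that the node weights are positive. We never need the portions to be convex or free of cusps, since each line $\ell_\beta$ is treated locally in $\beta$.

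Two finer questions are not addressed. We do not exclude a set of $o(n^2)$ exceptional nodes in the frozen regions; for the 6V model with $c\ge\max(a,b)$, the outermost path itself is controlled in \cite{LZ}. Also, like the tangent method, the proof says nothing about the region enclosed by $\cA$, away from $\cA$.

\appendix

\section{Filling the strip}\label{app:strip}

Fix $h\in\cC$ and column angles corresponding to $\beta_1\ge\dots\ge\beta_M$. We show that the fillings of the strip have total weight $\exp(\sum_k\beta_ky_k+o(Mn))$.

A vertical line in the strip is crossed by $O(M)$ defects, so a filling has $O(M^2)$ non-vertical defects. They determine the filling, so there are $e^{O(M^2\log(n/M))}=e^{o(Mn)}$ fillings. It therefore suffices to find the largest weight.

Apart from $O(M^2)$ nodes, every node is frozen or is crossed by one vertical path. If the $k$-th column from the right has $N_k$ vertical defects, the weight of the filling is $\exp(\sum_k\beta_kN_k+O(M^2))$. Put $T_d=N_1+\dots+N_d$ and $Y_d=y_1+\dots+y_d$. Let $h(d,j)$ be the height in row $j$ just to the left of the $d$-th column from the right. Summing over the middle rows,
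\[
T_d=\sum_jh(d,j)+O(M^2),\qquad Y_d=\sum_j\min\bigl(d,h(M,j)\bigr)+O(M^2).
\]
In particular $T_M=Y_M+O(M^2)$.

The height does not increase when we walk northeast. Together with Lemma~\ref{lem:ext}(i), this gives $h(d,j)\le\min(d,h(M,j-M-1))$. So $T_d\le Y_d+O(M^2)$ for every filling.

Now apply the construction of Lemma~\ref{lem:ext}(ii), with $G^-$ any extension of $h$ and $G^+=\max(G^-,h^+)$. A prolonged line moves by at most $M$ rows, so the resulting filling has $h(d,j)\ge\min(d,h(M,j+M+1))$. For this filling, $T_d=Y_d+O(M^2)$ for all $d$ at once. Since
\[
\sum_k\beta_kN_k=\beta_MT_M+\sum_{d<M}(\beta_d-\beta_{d+1})\,T_d
\]
and the differences $\beta_d-\beta_{d+1}$ are nonnegative with bounded sum, the largest weight is $\exp(\sum_k\beta_ky_k+O(M^2))$.

\section{Counting free paths}\label{app:free}

\subsection{A harmonic function}
We use the one-particle Bethe wave function on the Kagome lattice. Let $q=p$ for $\sE$ and $q=L-p$ for $\sV$. Then $0<q-\theta<L$ for each of the angles $\theta$ in \eqref{eq:angles}.

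Let $\chi$ be a positive function on the Kagome faces that is multiplied by $\tau(q-\theta)$ when we cross a line of angle $\theta$ from its right to its left. For an edge $e$ on such a line, put
\[
\psi_\beta(e)=\frac{\chi(\text{face to the right of }e)}{a(q-\theta)} .
\]
By \eqref{eq:beta}, $\psi_\beta$ equals $e^{\beta Y-\Lambda(\beta)X}$ near the node $(X,Y)$, up to bounded factors.

Consider a crossing of lines with angles $\theta_1<\theta_2$. Let $e_1,e_2$ be its incoming edges, $e_1',e_2'$ their continuations, and $a,b,c$ its weights. Then $\psi=\psi_\beta$ satisfies
\begin{equation}\label{eq:harm}
a\,\psi(e_1)=b\,\psi(e_1')+c\,\psi(e_2'),\qquad a\,\psi(e_2)=c\,\psi(e_1')+b\,\psi(e_2').
\end{equation}
Indeed, with $\theta=\theta_2-\theta_1$ and $v=q-\theta_2$, these are the trigonometric identities
\[
a(\theta)a(v)=b(\theta)b(v)+c\,a(v+\theta),\qquad a(\theta)b(v+\theta)=c\,b(v)+b(\theta)a(v+\theta).
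\]

\subsection{Proof of Lemma~\ref{lem:free}(i)}
Let $\psi$ be any positive solution of \eqref{eq:harm}. Since $b+c\ge a$, the Cauchy-Schwarz inequality gives $\psi(e_1)\psi(e_2)\ge\psi(e_1')\psi(e_2')$. Pass the paths through the crossings one at a time. At a crossing used by one path apply \eqref{eq:harm}, and at a crossing used by two apply this inequality. We obtain
\[
\sum w\prod_k\psi(\text{last edge of path }k)\le\prod_k\psi(\text{first edge of path }k).
\]
Take for $\psi$ the sum of the functions $\psi_\beta$ over the finitely many tilts, each normalized to equal $1$ on an edge next to $nz$. The right-hand side is then $e^{o(Mn)}$. On the left, the $k$-th factor is at least $\exp(\beta_ky_k-n\Phi_z(\beta_k)-O(M))$. This proves (i).

\subsection{Proof of Lemma~\ref{lem:free}(ii)}
Consider one path that starts on a horizontal edge, and let $\Delta$ be its vertical displacement across $N$ columns. By \eqref{eq:harm}, the weights multiplied by ratios of $\psi_{\beta'}$ are the transition probabilities of a Markov chain. This chain leaves each column almost surely, so
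\[
\sum w\,e^{\beta'\Delta}=e^{N\Lambda(\beta')+O(1)}\qquad(\beta'>\beta_0).
\]
By Chernoff's bound, $\Delta/N$ concentrates at $\Lambda'(\beta')$ under these tilted weights.

Fix $\epsilon>0$. Take $\beta'$ slightly above and slightly below $\beta$, and append a horizontal step to each path. Since $\Lambda''>0$, for large $N$ we get two sets of blocks with the following properties. All blocks in a set have the same displacement, the two slopes lie on either side of $\Lambda'(\beta)$, and each set satisfies $\sum w\,e^{\beta\Delta}\ge e^{N(\Lambda(\beta)-\epsilon)}$.

Concatenate blocks, using at each stage the set that heads towards the given line, and finish with horizontal steps. The resulting paths stay in a tube of width $O(N)$. Take $r$ vertical translates of this tube, with no nodes in common, on the prescribed side of the line. They lie within $O(NM)$ of the line, and their total tilted weight is at least
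\[
\exp\bigl(nr(\Phi_z(\beta)-\epsilon)-O(NM^2)\bigr).
\]
Letting $\epsilon\to0$ slowly with $n$, so that $NM=o(n)$, proves (ii).

\end{document}
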